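\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{theorem*}{Theorem}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hG}{\widehat G}
\newcommand{\hT}{\widehat T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
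\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\Fq}{\overline{\mathbb F}_q}

\begin{document}

\title{Distinguished representations over local fields and quadratic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{base change, distinguished representation, Prasad's conjecture}
\subjclass[2020]{22E50, 11S37 (Primary)}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$, and let $F'/F$ be a separable quadratic extension. Prasad has conjectured that an irreducible representation of $G(F')$ which is distinguished by a certain quadratic character of $G(F)$ comes by base change from the opposite group of $G$. We prove this for the semisimple parameters of Fargues and Scholze, with no restriction on the group, the field or the representation. The result holds for $\ell$-modular representations as well.
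\end{abstract}

\maketitle

\section{Introduction}\label{I}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $F'$ be a separable quadratic extension of $F$, with non-trivial automorphism $\sigma$. Consider a connected reductive group $G$ over $F$. To these data Prasad \cite{Pr2} attaches a character $\omega_G$ of $G(F)$, of order at most $2$, and a quasi-split group $G^{\op}$ over $F$. The dual group of $G^{\op}$ is that of $G$, with the Galois action twisted by the Chevalley involution through $\Gal(F'/F)$. Thus a Langlands parameter of $G^{\op}$ restricts to a parameter of $G$ over $F'$. Let $k$ be $\Ql$ or $\Fl$, where $\ell\ne p$. For an irreducible smooth $k$-representation $\pi$ of $G(F')$, write $\phi_\pi$ for the semisimple parameter constructed by Fargues and Scholze \cite{FS}.

\begin{theorem*}
If $\Hom_{G(F)}(\pi,\omega_G)\neq0$, there is a semisimple parameter $\phi^{\op}$ of $G^{\op}$ over $F$ such that
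$$(\star)\qquad\qquad \phi_\pi=\phi^{\op}|_{W_{F'}}.$$
\end{theorem*}

There is no hypothesis on $p$ or on the characteristic of $F$. The group need not be quasi-split, and $\pi$ need not be generic or tempered. In \S\ref{L} we state a wider result, where $\omega_G$ is replaced by any character coming from the centre of the dual group, for instance the trivial one. It implies that $\pi^\sigma$ and $\pi^\vee$ have the same parameter when $\pi$ has a non-zero $G(F)$-invariant linear form.

The question comes from finite fields. There base change is Shintani lifting, defined by a character identity \cite{Sh,Kaw}, and Henniart and Wang \cite{HW} showed that Weil representations lift to Weil representations. For a quadratic extension, lifts can also be recognised by their invariant forms. By a theorem of Gow \cite{Go}, an irreducible representation of $\GL_n(\mathbb F_{q^2})$ has a $\GL_n(\mathbb F_q)$-invariant form exactly when it is a lift from the unitary group, and the two groups may be interchanged. Other finite groups are treated in \cite{Pr1,Lus}, and general symmetric spaces in \cite{Da}.

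Over local fields, Prasad conjectured $(\star)$ for quasi-split groups and generic $L$-packets, together with a formula for the dimension of the space of forms \cite{Pr2}. Results are known for $\GL_n$ \cite{Fl,Kab,AR,Mat}, for unitary groups \cite{FLO}, for $\mathrm{SL}_n$ \cite{AP}, for $\mathrm{GSp}_4$ \cite{Lu}, for the Steinberg representation \cite{BP} and for regular supercuspidal representations \cite{Zh,Wa}. For modular representations of linear groups, see \cite{Se,CLL}. We know of no earlier result that covers all reductive groups and all their representations. In many cases $\phi_\pi$ has been compared with the parameters obtained by other methods \cite{HKW,DHKZ,CF}, and the theorem then applies to those. We do not prove the multiplicity formula, and we say nothing about monodromy, which $\phi_\pi$ does not record.

The proof takes place on the Fargues--Fontaine curve. The curve $X'$ of $F'$ is an \'etale double cover of the curve $X$ of $F$. Pull back a bundle from $X$, and modify it at a point $x$ of $X'$. The result can also be obtained from another bundle on $X$, by the inverse modification at $\sigma x$. So when Hecke operators are applied to the sheaf that geometrizes $G(F')/G(F)$, the action of $W_{F'}$ extends to $W_F$, with a twist by the Chevalley involution (\S\ref{S}, \S\ref{E}). Excursion operators turn that action into an extension of $\phi_\pi$ (\S\ref{Su}). One central element of the dual group is left undetermined. We compute it by testing the result on a principal series (\S\ref{PS}), and this accounts for the character $\omega_G$ (\S\ref{End}).

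Excursion operators are due to V.~Lafforgue \cite{La}. The idea that Hecke operators acting on a period sheaf see a smaller dual group is that of Gaitsgory and Nadler \cite{GN} and of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. Our argument may be seen as a twisted form of the computation of $\phi_{\pi^\vee}$ in \cite[Proposition IX.5.3]{FS}, which corresponds to the split algebra $F'=F\times F$.

\medskip
\emph{Plan}
\begin{itemize}
\item[1.] Introduction
\item[2.] Notation
\item[3.] Lifting from the opposite group
\item[4.] The switching involution
\item[5.] Extended action of the Weil group
\item[6.] Support of the period module
\item[7.] The case of a principal series
\item[8.] End of proof
\end{itemize}

\section{Notation}\label{N}

We write $W$ and $W'$ for the Weil groups of $F$ and $F'$, and $\eta:W\to\{\pm1\}$ for the character with kernel $W'$. The residue field of $F$ has $q$ elements. Let $\mathcal O$ be the ring of integers of $\mathbb Q_\ell(\sqrt q,\sqrt{-1})$, let $\varpi$ be a uniformizer of $\mathcal O$, and fix the structure of $k$ as an $\mathcal O$-algebra. Normalizations over an extension of $F$ use the corresponding power of $\sqrt q$. Put $A=\mathcal O$ if $k=\Ql$, and $A=\mathcal O/\varpi$ if $k=\Fl$, so that $k$ is flat over $A$. The letter $\Lambda$ stands for any of the rings $A/\varpi^m$, $m\geq1$. Representations of group schemes over $A$ are on finite free $A$-modules.

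The dual group $\hG$ has a $W$-stable pinning, with maximal torus $\hT$. The action of $W$ factors through the Galois group $Q$ of a finite extension of $F$ containing $F'$, and $Q'$ denotes the image of $W'$ in $Q$. Let $2\rho:\mathbb G_m\to\hT$ be the sum of the positive coroots of $\hG$. Let $c$ be the Chevalley involution: it preserves the pinning and acts on $\hT$ by $s\mapsto w_0(s)^{-1}$, where $w_0$ is the longest element of the Weyl group. Put
$$r=2\rho(\sqrt{-1}),\qquad \theta=\Ad(r)\circ c .$$
Both $c$ and $\theta$ are involutions which commute with $W$, fix $2\rho$ and invert the centre $Z(\hG)$.

All parameters are semisimple, and are taken up to conjugation by the dual group. For $\gamma\in W'^n$ and $f\in A[(\hG\rtimes Q')^n]^{\hG}$, Fargues and Scholze construct an element $z_{f,\gamma}$ of the Bernstein centre of $G(F')$ over $A$. It acts on an irreducible $\pi$ by the scalar $f(\phi_\pi(\gamma_1),\dots,\phi_\pi(\gamma_n))$, and these scalars determine $\phi_\pi$ \cite[\S IX.4]{FS}. We use the following properties \cite[Theorem IX.0.5]{FS}. The map $\pi\mapsto\phi_\pi$ agrees with class field theory for tori, and $\phi_{\pi^\vee}=c\circ\phi_\pi$. It is compatible with twisting, with normalized parabolic induction, with restriction of scalars, and with homomorphisms inducing an isomorphism of adjoint groups.

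\section{Lifting from the opposite group}\label{L}

The $L$-group of $\operatorname{Res}_{F'/F}G$ is $(\hG\times\hG)\rtimes W$, where $w\in W$ acts on both factors and exchanges them if $w\notin W'$. Write $\Phi_\pi$ for the parameter of $\pi$ with values in that group. Restricting $\Phi_\pi$ to $W'$ and projecting on the first factor gives $\phi_\pi$. By Shapiro's lemma this property determines $\Phi_\pi$.

A continuous cocycle $a:W\to Z(\hG)(k)$, for the discrete topology on $k$, defines a character $\chi_a$ of $G(F)$ \cite[10.2]{Bo}. If the derived group $G_{\rm der}$ is simply connected, $Z(\hG)$ is dual to the torus $G/G_{\rm der}$ and $\chi_a$ is given by class field theory. In general $\chi_a$ is the character whose inflation to a $z$-extension of $G$ is obtained in that way. Prasad's character is
$$\omega_G=\chi_{a_G},\qquad\text{where}\quad a_G(w)=2\rho(\eta(w)).$$

For a cocycle $a$, put
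$$H_a=\{(g_1,g_2)\rtimes w\ :\ g_2=c(g_1)\,a(w)\}\subset(\hG\times\hG)\rtimes W .$$
Since $c$ inverts the centre, the condition is symmetric in $g_1$ and $g_2$, and $H_a$ is a subgroup. Conjugation by a central element $(z_1,z_2)$ takes $H_a$ to $H_{a\cdot\partial(z_1z_2)}$, where $\partial z(w)=z\,w(z)^{-1}$. For the trivial cocycle, $H_1$ is the $L$-group of $G^{\op}$, embedded by $g\mapsto(g,c(g))$. Here is the general form of our result.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible smooth $k$-representation of $G(F')$, and let $a$ be a cocycle as above. If $\Hom_{G(F)}(\pi,\chi_a)\neq0$, then $\Phi_\pi$ is conjugate to a parameter with values in $H_{aa_G}$.
\end{theorem}

As $a_G^2=1$, the case $a=a_G$ is the theorem of the introduction. We record two consequences before starting the proof.

\begin{corollary}
(i) If $\Hom_{G(F)}(\pi,\chi)\ne0$ for $\chi=1$ or $\chi=\omega_G$, then $\phi_{\pi^\sigma}=\phi_{\pi^\vee}$.

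(ii) Assume that $G$ is simply connected and that its absolute Weyl group contains $-1$; for example $G$ is $\mathrm{Sp}_{2n}$, or is of type $G_2$, $F_4$ or $E_8$. If $\pi$ has a non-zero $G(F)$-invariant linear form, then $\phi_\pi$ extends to a parameter $W\to\hG\rtimes W$.
\end{corollary}

\begin{proof}
On $W'$ the two components of $\Phi_\pi$ are $\phi_\pi$ and $\phi_{\pi^\sigma}$. In (i) the cocycle $aa_G$ is trivial on $W'$, so $\phi_{\pi^\sigma}=c\circ\phi_\pi$. In (ii) both $Z(\hG)$ and $c$ are trivial.
\end{proof}

For $G=\GL_n$ and $a=1$, the theorem says that $\phi_\pi$ is conjugate-orthogonal. For a unitary group attached to $F'/F$, it says that $\phi_\pi$ extends to an $n$-dimensional representation of $W$. This agrees with the results quoted in \S\ref{I}.

\section{The switching involution}\label{S}

We work with v-stacks over $\Fq$. For a perfectoid space $S$, let $X_S$ be the Fargues--Fontaine curve of $F$. The curve of $F'$ is the \'etale double cover $X'_S=X_S\times_FF'$, with involution $\sigma$. Let $\Div$ and $\Div'$ be the spaces of degree one divisors on the two curves. Put $P=\Spd C$, where $C$ is a completed algebraic closure of $F$. Then $\Div=P/W$ and $\Div'=P/W'$.

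For a finite set $I$, the local Hecke stack $\Hk_I$ classifies points $(x_i)\in(\Div')^I$, called legs, together with two $G$-bundles on the completion of $X'_S$ along $D=\sum x_i$ and an isomorphism between them away from $D$. Geometric Satake attaches to a representation $V$ of $(\hG\rtimes Q')^I$ a perverse sheaf $\cS_V$ of $\Lambda$-modules on $\Hk_I$. We use the following facts \cite[\S VI.9 and Theorem VI.11.1]{FS}.
\begin{itemize}
\item The functor $V\mapsto\cS_V$ is exact.
\item Where the legs in a subset $K\subset I$ are distinct from the others, $\Hk_I$ is the product $\Hk_K\times\Hk_{I\setminus K}$, and $\cS_{V_1\boxtimes V_2}=\cS_{V_1}\boxtimes\cS_{V_2}$.
\item Pull-back along the map $\Delta_\zeta:(\Div')^J\to(\Div')^I$ defined by $\zeta:I\to J$ corresponds to restriction of representations.
\item Morphisms in the Satake category extend uniquely from the locus where the legs are pairwise distinct.
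\end{itemize}

The stack $\Hk_I$ has two commuting involutions. The first, $\sw$, exchanges the two bundles and inverts the isomorphism. The second, $\sigma$, transports everything from $D$ to $\sigma D$. We are interested in their product $j=\sigma\circ\sw$.

\begin{lemma}\label{one}
There is an element $\varepsilon\in Z(\hG)(\mathcal O)$, fixed by $W$ and by $\theta$, with the following property. Let $\mathcal N$ be the group generated by $\hG\rtimes Q$ and an element $t$ commuting with $Q$, such that
$$tgt^{-1}=\theta(g)\quad(g\in\hG),\qquad t^2=\varepsilon .$$
Let $\cH\subset\mathcal N$ be the subgroup of the elements $gwt^e$ with $\eta(w)=(-1)^e$. Then for every representation $V$ of $\cH$ the sheaf $\cS_V$, with one leg, is $j$-equivariant. This structure is natural in $V$ and compatible with tensor products. If $V$ is a representation of $Q$, it comes from the local system defined by $V$ on $\Div$.

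Moreover $\varepsilon$ is unchanged if $F$ is replaced by a finite separable extension.
\end{lemma}

Note that $\cH$ is an extension of $Q$ by $\hG$ which contains $\hG\rtimes Q'$ with index $2$.

\begin{proof}
The two involutions are defined for all $I$ and commute with the maps $\Delta_\zeta$. So they act on the one-leg Satake category by tensor functors. The $\sigma$-equivariant objects form the Satake category of $G$ over $F$, that is, the representations of $\hG\rtimes W$. On that category $\sw^*$ is isomorphic to $V\mapsto V\circ\theta$, as a tensor functor linear over the representations of $W$ \cite[Proposition VI.12.1]{FS}; this holds with coefficients in $\mathcal O$.

Fix such an isomorphism. The identity $\sw\circ\sw=\mathrm{id}$ becomes a tensor automorphism of the identity functor, trivial on the representations of $W$. This is an element $\varepsilon$ of $Z(\hG)$ fixed by $W$, and it is fixed by $\theta$ because $\sw$ defines an action of $\Z/2$. The objects equivariant under both involutions are then the representations of $\mathcal N$, with $W$ in place of $Q$. A $j$-equivariant object is the same as an object equivariant under both involutions which is a module over the algebra of functions on $\langle\sigma,\sw\rangle/\langle j\rangle=\mathcal N/\cH$. Such modules are the representations of $\cH$. This gives the first assertions.

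Over the geometric point $P$, two isomorphisms between $\sw^*$ and $V\mapsto V\circ\theta$ differ by an element $z\in Z(\hG)$. The corresponding elements $\varepsilon$ differ by $z\theta(z)=1$. So $\varepsilon$ depends only on the Satake category over $P$ with its involution $\sw$, and a finite separable extension of $F$ does not change these.
\end{proof}

We shall see in \S\ref{PS} that $\varepsilon=1$. Until then we do not use its value.

Now let $I$ be arbitrary. Let $\Omega^\circ\subset(\Div')^I$ be the open locus where $x_i\neq x_{i'}$ and $x_i\ne\sigma x_{i'}$ for all $i\ne i'$. For $K\subset I$, let $\Omega_K\supset\Omega^\circ$ be the open locus defined by
$$x_i\neq\sigma x_{i'}\ \text{ for all }i\ne i',\qquad x_i\ne x_{i'}\ \text{ for }i\in K,\ i'\notin K .$$
It is stable under the involution $\sigma_K$ which applies $\sigma$ to the legs in $K$. Over $\Omega_K$, the involution $j_K=j\times\mathrm{id}$ of $\Hk_K\times\Hk_{I\setminus K}$ lifts $\sigma_K$ to $\Hk_I$.

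\begin{lemma}\label{many}
For every representation $V$ of $\cH^I$ and every $K\subset I$, there is an isomorphism $u_K:j_K^*\cS_V\to\cS_V$ over $\Omega_K$, with the following properties.

(i) It is natural in $V$, and compatible with tensoring by the local systems on $\Div^I$ defined by representations of $Q^I$.

(ii) Over $\Omega^\circ$, the $u_K$ make $\cS_V$ equivariant under $(\Z/2)^I$.

(iii) For $\zeta:I\to J$ and $K\subset J$, the map $\Delta_\zeta$ sends $\Omega^\circ$ into $\Omega_{\zeta^{-1}K}$, and $u_{\zeta^{-1}K}$ pulls back to $u_K$.
\end{lemma}

\begin{proof}
First let $V=\boxtimes_{i}V_i$, and put $V_K=\boxtimes_{i\in K}V_i$. Where the legs are pairwise distinct, Lemma \ref{one} gives an isomorphism $j^*\cS_{V_K}\to\cS_{V_K}$. It extends uniquely to $\Hk_K$. We let $u_K$ be its product with the identity of $\cS_{V_{I\setminus K}}$. Then (i) and (ii) are clear. The tensor structure of $j^*$ is defined by restricting such extensions to the diagonal. So (iii) follows from the compatibility with tensor products, and with the trivial representation, in Lemma \ref{one}.

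A morphism between exterior tensor products is a sum of tensor products of morphisms, so $u_K$ is natural on direct sums of such products. Any $V$ embeds in such a direct sum, with free cokernel: use the coaction $V\to V\otimes A[\cH]^{\otimes I}$, which is functorial in $V$. Doing the same with the cokernel, and using exactness, we see that $u_K$ extends uniquely to a natural isomorphism for all $V$. Properties (i) to (iii) follow by uniqueness.
\end{proof}

\section{Extended action of the Weil group}\label{E}

For an open subset $\Omega$ of $(\Div')^I$, write $P(\Omega)$ for its inverse image in $P^I$. The next lemma is a variant of \cite[Proposition VI.9.3]{FS}.

\begin{lemma}\label{const}
Let $\Omega$ be $\Omega^\circ$ or one of the $\Omega_K$. Let $N$ be a discrete set with a continuous action of $W'^I$. If a locally constant map $s:P(\Omega)\to N$ is equivariant under an open subgroup of the inertia subgroup of $W'^I$, then it is constant.
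\end{lemma}

\begin{proof}
Let $L\subset C$ be a finite separable extension of the completed maximal unramified extension of $F'$. We claim that the inverse image $\Omega_L$ of $\Omega$ in $(\Spd L)^I$ is connected. We prove this for the complement $\Omega$ of any union of loci $x_i=x_{i'}$ or $x_i=\sigma x_{i'}$ with $i\neq i'$, by induction on $|I|$.

Adjoining the $p$-power roots of a uniformizer to $L$ and completing, we get a perfectoid field $L_\infty$ with tilt $\Fq((T^{1/p^\infty}))$. The map $\Spd L_\infty\to\Spd L$ is surjective, so it is enough to treat the inverse image of $\Omega$ in $(\Spd L_\infty)^I$. For any $S$, the product $S\times\Spd L_\infty$ is the punctured open unit disc over $S$. Hence forgetting one leg is an open map, onto the corresponding space for the other legs.

Consider its fibre over a geometric point $\Spa(C',\mathcal O_{C'})$. It is the punctured disc over $C'$, minus the inverse image of finitely many $C'$-points of $\Div'$. As $\Spd L_\infty\to\Div'$ is quasi-pro-\'etale, only $C'$-rational points are removed. The Berkovich space of the fibre is therefore a tree with some leaves removed, and the fibre is connected. If the total space were the disjoint union of two non-empty open subsets, their images would be open and would meet, by the induction hypothesis. They would then meet at a point of rank one, whose fibre would be disconnected. This proves the claim.

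Choose $L$ so that $s$ is equivariant under the group $U$ of the torsor $P(\Omega)\to\Omega_L$. The inverse image under $s$ of a $U$-orbit in $N$ is open, closed and $U$-stable. By the claim, the image of $s$ is a single orbit, which is finite. After enlarging $L$ we may assume that $U$ acts trivially on that orbit. Then the claim shows in the same way that $s$ takes a single value.
\end{proof}

Let $\Bun$ and $\Bun'$ be the stacks of $G$-bundles on $X_S$ and on $X'_S$, and let $\beta:\Bun\to\Bun'$ be given by pull-back. The fibre of $\beta$ over $\cE\in\Bun'(S)$ classifies the descent data on $\cE$. These are the sections over $X_S$ of a smooth affine scheme, a form of $(\operatorname{Res}_{F'/F}G)/G$. So the fibre is a locally spatial diamond, compactifiable over $S$ \cite[Theorem IV.4.2]{FS}. It is locally of finite transcendence dimension, as it embeds in a Banach--Colmez space locally on $S$. We may therefore define the \emph{period sheaf}
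$$\cP=\beta_!\Lambda .$$

Let $\iota:[*/G(F')]\to\Bun'$ be the open stratum of trivial bundles. The descent data on the trivial bundle form the locally profinite set of elements of norm $1$,
$$\Sigma=\{\delta\in G(F')\ :\ \delta\sigma(\delta)=1\},$$
on which $G(F')$ acts by $\sigma$-conjugation. Thus $\iota^*\cP$ is the representation $C_c^\infty(\Sigma,\Lambda)$, in degree $0$. The orbit maps of $\Sigma$ are submersive, so the orbits are open and closed. The orbit of $1$ is $G(F')/G(F)$.

For a representation $V$ of $\hG$, let $T_V$ be the Hecke operator on $\Bun'$ at a geometric point of $\Div'$. Put
$$M_\Lambda(V)=H^0(\iota^*T_V\cP),\qquad M(V)=\prod_{m\geq1}M_{A/\varpi^m}(V).$$
These are $A$-linear functors, with values in $G(F')$-modules. If $V$ is a representation of $(\hG\rtimes Q')^I$, we write $M_\Lambda(V)$ and $M(V)$ for their values on the restriction of $V$ to the diagonal $\hG$. In that case $T_V\cP$ is defined on $\Bun'\times(\Div')^I$, and comes from $\Bun'\times[*/W'^I]$ \cite[Corollary IX.2.3]{FS}. Let $\mathcal M(V)$ be the cohomology sheaf in degree $0$ of its fibre at the trivial bundle. This is the sheaf on $(\Div')^I$ attached to a continuous action of $W'^I$ on $M_\Lambda(V)$. Its pull-back to $P^I$ is constant.

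\begin{proposition}\label{ext}
For every representation $V$ of $\cH^I$, the action of $W'^I$ on $M(V)$ extends to an action of $W^I$ which commutes with $G(F')$ and has the following properties.

(a) It is natural in $V$.

(b) Let $\zeta:I\to J$ be a map, and let $V^\zeta$ be the restriction of $V$ along $\cH^J\to\cH^I$. Then $\gamma\in W^J$ acts on $M(V^\zeta)=M(V)$ as $(\gamma_{\zeta(i)})_{i\in I}$.

(c) If $V_0$ is a representation of $Q^I$, then $M(V_0\otimes V)=V_0\otimes M(V)$ as $W^I$-modules.
\end{proposition}

\begin{proof}
It suffices to treat each $M_\Lambda(V)$. Let $\mathcal X_I$ be the stack which classifies legs $(x_i)$, a bundle $\cE_0$ on $X_S$, and a modification $\beta(\cE_0)\dashrightarrow\cE$ along $D=\sum x_i$. It has maps
$$h:\mathcal X_I\to\Bun'\times(\Div')^I,\qquad b:\mathcal X_I\to\Hk_I .$$
The first remembers $\cE$ and the legs, and the second completes the modification along $D$. By base change, $T_V\cP=h_!\,b^*\cS_V$.

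Suppose that $D$ and $\sigma D$ are disjoint, as is the case over each $\Omega_K$. The descent datum of $\beta(\cE_0)$ gives an isomorphism
$$v:\sigma^*\cE\dashrightarrow\cE,\qquad v\circ\sigma^*v=\mathrm{id},$$
defined away from $D\cup\sigma D$ and meromorphic along it. Conversely, let $(\cE,v)$ be such a pair. By Beauville--Laszlo gluing, there is a bundle $\cE^\flat$ which equals $\cE$ away from $D$, and equals $v(\sigma^*\cE)$ along $D$. Since $\cE^\flat=\cE$ along $\sigma D$, the map $v:\sigma^*\cE^\flat\dashrightarrow\cE^\flat$ is an isomorphism along $D$. It is then one along $\sigma D$ too, because $v\circ\sigma^*v=\mathrm{id}$. So $v$ is a descent datum on $\cE^\flat$, and $\cE^\flat=\beta(\cE_0)$ for a bundle $\cE_0$ on $X_S$.

The two constructions are inverse to each other. Hence over $\Omega_K$ the stack $\mathcal X_I$ classifies the triples $((x_i),\cE,v)$, and $b$ sends such a triple to the completion of $v$ along $D$.

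The conditions on $(\cE,v)$ involve only $D\cup\sigma D$. So $\sigma_K$ lifts to $\mathcal X_I$ over $\Omega_K$, by leaving $\cE$ and $v$ unchanged. The map $h$ is equivariant, for the trivial action on $\Bun'$. Put $D_K=\sum_{i\in K}x_i$. As $\sigma^*v=v^{-1}$, the completion of $v$ along $\sigma D_K$ is the transport by $\sigma$ of the inverse of its completion along $D_K$. In other words
$$b\circ\sigma_K=j_K\circ b .$$
Therefore $u_K$ induces an isomorphism $\sigma_K^*\mathcal M(V)\to\mathcal M(V)$ over $\Omega_K$, commuting with $G(F')$. By Lemma \ref{many} (ii), the restriction of $\mathcal M(V)$ to $\Omega^\circ$ descends to $\Omega^\circ/(\Z/2)^I\subset\Div^I$.

Now $P(\Omega^\circ)$ is a $W^I$-torsor over that quotient. So $W^I$ acts on the sections of $\mathcal M(V)$ over $P(\Omega^\circ)$, extending the action of $W'^I$. These sections are the locally constant maps $P(\Omega^\circ)\to M_\Lambda(V)$. By Lemma \ref{const}, the constant ones are exactly those fixed by an open subgroup of the inertia subgroup of $W'^I$. That subgroup is normal in $W^I$, so $W^I$ preserves the constant sections. This defines its action on $M_\Lambda(V)$. Properties (a) and (c) come from Lemma \ref{many} (i).

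For (b), let $\gamma\in W^J$, and let $K$ be the set of indices at which $\gamma$ is not in $W'$. The element $\gamma^\zeta=(\gamma_{\zeta(i)})_i$ preserves $P(\Omega_{\zeta^{-1}K})$, and $u_{\zeta^{-1}K}$ makes it act on the sections of $\mathcal M(V)$ over that larger space. By Lemma \ref{const} it again preserves the constant sections. Restricting to $P(\Omega^\circ)$, we see that it acts on them in the way just defined. Pull back along $\Delta_\zeta$, which takes constant sections to constant sections. By Lemma \ref{many} (iii), the action of $\gamma^\zeta$ becomes that of $\gamma$.
\end{proof}

\section{Support of the period module}\label{Su}

Put $M=M(1)=\prod_m C_c^\infty(\Sigma,A/\varpi^m)$. The following proposition is Lafforgue's construction \cite[\S10]{La}, applied to the modules $M(V)$. We go through the proof because the coefficients are integral and $\cH$ is not yet known to be a semi-direct product.

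\begin{proposition}\label{exc}
For $n\ge1$ and $\gamma\in W^n$ there are $A$-algebra homomorphisms $\Theta_\gamma:A[\cH^n]^{\hG}\to\End_{G(F')}(M)$, whose images commute with each other, such that:

(i) $\Theta_{u(\gamma)}(f)=\Theta_\gamma(f\circ u)$ for every tuple $u$ of words in $n$ letters and their inverses;

(ii) if $f$ comes from $Q^n$, then $\Theta_\gamma(f)$ is the scalar $f(\gamma)$;

(iii) if $\gamma\in W'^n$, then $\Theta_\gamma(f)$ is the action of $z_{f',\gamma}$, where $f'$ is the restriction of $f$ to $(\hG\rtimes Q')^n$.
\end{proposition}

\begin{proof}
Let $V$ be a representation of $\cH^I$, and let $x:1\to V$ and $\xi:V\to1$ be invariant under the diagonal $\hG$. For $\gamma\in W^I$ consider the operator $M(\xi)\circ\gamma\circ M(x)$ on $M$. It depends only on $\gamma$ and on the function $f(h)=\langle\xi,hx\rangle$. Indeed $y\mapsto\langle\xi,(\cdot)y\rangle$ maps $V$ to $A[\hG\backslash\cH^I]$, sends $x$ to $f$, and turns $\xi$ into evaluation at $1$. By (a), we may compute the operator in any finitely generated subrepresentation of $A[\hG\backslash\cH^I]$ containing $f$. Call it $S(f,\gamma)$. It is defined for every $f\in A[\hG\backslash\cH^I/\hG]$, and it is linear in $f$. By (b) it is compatible with maps of index sets.

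Next we show that
\begin{equation}\label{prod}
S(f_1\boxtimes f_2,(\gamma_1,\gamma_2))=S(f_1,\gamma_1)\,S(f_2,\gamma_2)
\end{equation}
for data indexed by two sets $I_1$ and $I_2$. The map $M(x_1\otimes1):M(V_2)\to M(V_1\otimes V_2)$ is $W^{I_2}$-equivariant. To see this, use (b) to replace $I_1$ by a single element. Then $x_1$ lies in $V_1^{\hG}$, which is a representation of $Q$, and we conclude by (a) and (c). Dually, $M(1\otimes\xi_2)$ is $W^{I_1}$-equivariant. Writing $(\gamma_1,\gamma_2)=(\gamma_1,1)(1,\gamma_2)$, we get \eqref{prod}. By symmetry the operators commute, and by (b) the map $S(\cdot,\gamma)$ is multiplicative.

For $f$ on $\cH^I$, put $f^\sharp(h,h',h'')=f(hh'^{-1}h'')$. We claim that
\begin{equation}\label{word}
S(f^\sharp,(\gamma,\gamma',\gamma''))=S(f,\gamma\gamma'^{-1}\gamma'').
\end{equation}
The function $f^\sharp$ is the coefficient of $V\boxtimes V^\vee\boxtimes V$ given by $\mathrm{coev}\otimes x$ and $\xi\otimes\mathrm{ev}$. By (a) and (b), elements of the form $(\alpha,\alpha,1)$ act trivially on the image of $M(\mathrm{coev}\otimes1)$. Likewise $M(1\otimes\mathrm{ev})$ is unchanged by composition with elements $(1,\alpha,\alpha)$. So we may replace $(\gamma,\gamma',\gamma'')$ successively by
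$$(\gamma\gamma'^{-1},1,\gamma''),\qquad(\gamma\gamma'^{-1},\gamma''^{-1},1),\qquad(\gamma\gamma'^{-1}\gamma'',1,1).$$
Since $(1\otimes\mathrm{ev})\circ(\mathrm{coev}\otimes1)$ is the identity of $V$, this gives \eqref{word}.

Finally, for $f\in A[\cH^n]^{\hG}$, put $\tilde f(h_0,\dots,h_n)=f(h_0^{-1}h_1,\dots,h_0^{-1}h_n)$ and $\Theta_\gamma(f)=S(\tilde f,(1,\gamma))$. Property (i) follows from repeated use of \eqref{word} and (b), and (ii) follows from (c). For $\gamma\in W'^n$, the operator $\Theta_\gamma(f)$ is by construction the excursion operator of Fargues and Scholze on $\cP$, restricted along $\iota$. This is (iii).
\end{proof}

\begin{proposition}\label{supp}
Let $\pi$ be an irreducible smooth $k$-representation of $G(F')$ with $\Hom_{G(F)}(\pi,k)\neq0$. Then $\phi_\pi:W'\to\hG(k)\rtimes Q'$ extends to a semisimple homomorphism $W\to\cH(k)$ which lifts the projection $W\to Q$.
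\end{proposition}

\begin{proof}
The groups $G(F)$ and $G(F')$ are unimodular. By Frobenius reciprocity, $\pi^\vee$ is a quotient of $C_c^\infty(G(F')/G(F),k)$, hence of $C_c^\infty(\Sigma,k)$. Now $\phi_{\pi^\vee}$ is conjugate to $\theta\circ\phi_\pi$, and $\theta$ extends to the automorphism $\Ad(t)$ of $\cH$. So it is enough to extend $\phi_{\pi^\vee}$.

Let $\mathcal A\subset\End(M)$ be the commutative $A$-algebra generated by all the $\Theta_\gamma(f)$. Let $\mathcal A'$ be the subalgebra generated by those with $\gamma\in W'^n$. The map $C_c^\infty(\Sigma,A)\to M$ is injective. So an element of the Bernstein centre over $A$ which kills $M$ also kills $C_c^\infty(\Sigma,k)$, and hence $\pi^\vee$. By Proposition \ref{exc} (iii), the action of the $z_{f,\gamma}$ on $\pi^\vee$ thus defines a homomorphism
$$\psi':\mathcal A'\otimes_Ak\longrightarrow k .$$
By flatness, $\mathcal A'\otimes k$ is a subring of $\mathcal A\otimes k$, and $A[\cH^n]^{\hG}\otimes k=k[\cH^n]^{\hG}$.

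We claim that $\mathcal A\otimes k$ is integral over $\mathcal A'\otimes k$. Embed $\cH_k$ in some $\GL_N$. The algebra $k[\cH^n]^{\hG}$ is integral over $k[\cH^n]^{\cH}$, which is finite over $k[\GL_N^n]^{\GL_N}$ \cite{Vin,Mar}. The last algebra is generated by the coefficients of the characteristic polynomials of the words $u(h_1,\dots,h_n)$ \cite{Pro,Do}. Those coefficients are integral over the coefficients for the word $u^2$, since the eigenvalues of $u^2$ are the squares of those of $u$. For every $\gamma\in W^n$, the element $u(\gamma)^2$ lies in $W'$. By Proposition \ref{exc} (i), $\Theta_\gamma$ takes the coefficients for $u^2$ into $\mathcal A'\otimes k$. This proves the claim.

Hence $\psi'$ extends to a homomorphism $\psi:\mathcal A\otimes k\to k$. The maps $\psi\circ\Theta_\gamma:k[\cH^n]^{\hG}\to k$ are algebra homomorphisms, compatible with words. Any such system is of the form
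$$\psi(\Theta_\gamma(f))=f(\widetilde\phi(\gamma_1),\dots,\widetilde\phi(\gamma_n))$$
for a semisimple homomorphism $\widetilde\phi:W\to\cH(k)$, unique up to $\hG(k)$-conjugation. See \cite[Proposition 11.7]{La}, and \cite{BHKT,Qu} for arbitrary characteristic. By Proposition \ref{exc} (ii), $\widetilde\phi$ lifts $W\to Q$. Its restriction to the normal subgroup $W'$ is semisimple \cite[Theorem 3.10 and \S6]{BMR}, and has the same invariants as $\phi_{\pi^\vee}$. So the two are conjugate. As $W'$ is open in $W$, the extension is continuous.
\end{proof}

\section{The case of a principal series}\label{PS}

\begin{proposition}\label{eps}
The element $\varepsilon$ of Lemma \ref{one} is $1$.
\end{proposition}

\begin{proof}
The element $\varepsilon$ lies in $\hG(\mathcal O)$, does not depend on $F'$, and is unchanged by a finite separable extension of $F$. So we may assume that $k=\Ql$, that $G$ is split, and that $Q=\Gal(F'/F)$ for some separable quadratic extension $F'$. Then $\cH=\hG\sqcup\hG t$, where we now write $t$ for the product of $t$ with the non-trivial element of $Q$.

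Let $n_0$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under the principal homomorphism $\mathrm{SL}_2\to\hG$ attached to the pinning. It represents $w_0$. It is fixed by $c$ and inverted by $\Ad(r)$, so $\theta(n_0)=n_0^{-1}$. Hence $t_0=n_0t$ acts on $\hT$ by inversion, and
$$t_0^2=n_0\,\theta(n_0)\,\varepsilon=\varepsilon .$$

The points of $p$-power order are Zariski dense in $\hT$. So there is $\tau\in\hT(k)$, of order $p^N$ say, whose centralizer in $\hG$ is $\hT$. The compact group $F'^\times/F^\times$ is isomorphic to the group of elements of norm $1$ in $F'^\times$, and its pro-$p$ part has an element of infinite order. So there is a continuous surjection $F'^\times/F^\times\to\Z/p^N$. Let $\nu:W'\to\Z/p^N$ correspond to it by class field theory. For $w\in W\setminus W'$ we have
$$\nu(wuw^{-1})=-\nu(u)\quad(u\in W'),\qquad \nu(w^2)=0 .$$
Indeed $\sigma$ acts on $F'^\times/F^\times$ by inversion, and $w^2$ is the transfer of $w$, which corresponds to an element of $F^\times$.

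Let $B\supset T$ be a Borel subgroup and a split maximal torus of $G$. Let $\chi$ be the character of $T(F')$ with parameter $u\mapsto\tau^{\nu(u)}$; it is trivial on $T(F)$. The square root of the modulus character of $B(F')$ restricts to the modulus character of $B(F)$. So integration over the closed orbit $B(F)\backslash G(F)$ is a non-zero $G(F)$-invariant linear form on the representation obtained from $\chi$ by normalized induction. Some irreducible subquotient $\pi$ therefore has such a form, and $\phi_\pi(u)=\tau^{\nu(u)}$.

Let $\widetilde\phi$ be the extension of $\phi_\pi$ given by Proposition \ref{supp}, and put $y=\widetilde\phi(w)\in\hG t$. Then $y\tau y^{-1}=\tau^{-1}$ and $y^2=1$. The first relation shows that $yt_0^{-1}$ centralizes $\tau$, so $y=st_0$ with $s\in\hT$. The second gives $1=y^2=ss^{-1}t_0^2=\varepsilon$.
\end{proof}

\section{End of proof}\label{End}

We now prove Theorem \ref{main}, in three steps.

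\medskip
First let $a=1$. By Propositions \ref{supp} and \ref{eps}, $\phi_\pi$ extends to a homomorphism from $W$ to the semi-direct product $\hG\rtimes_\theta W$, where $w$ acts by $w$ if $w\in W'$ and by $\theta w$ otherwise. The map $g\rtimes w\mapsto(g,\theta(g))\rtimes w$ embeds that group in $(\hG\times\hG)\rtimes W$. The resulting parameter is conjugate to $\Phi_\pi$, by Shapiro's lemma. Conjugate it by $(1,r^{-1})$. The element $(g,\theta(g))\rtimes w$ becomes
$$(g,c(g))\rtimes w\quad\text{if }w\in W',\qquad (gr,\,c(g)r^{-1})\rtimes w\quad\text{if }w\notin W'.$$
Since $c(g)r^{-1}=c(gr)\,r^{-2}$ and $r^{-2}=2\rho(-1)$, both lie in $H_{a_G}$. This is the theorem for $a=1$.

\medskip
Next let $a$ be arbitrary, and assume that $G_{\rm der}$ is simply connected. Then $\chi_a$ comes from a character of $R(F)$, where $R=G/G_{\rm der}$. That character extends to a smooth character $\chi'$ of $R(F')$. Let $(a_1,a_2):W\to Z(\hG)\times Z(\hG)$ be a cocycle representing the parameter of $\chi'$ for $\operatorname{Res}_{F'/F}R$. The inclusion of $R$ in $\operatorname{Res}_{F'/F}R$ is dual to the product map, so $a_1a_2$ is cohomologous to $a$.

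The representation $\pi\otimes\chi'^{-1}$ has a non-zero $G(F)$-invariant form, so its parameter may be taken with values in $H_{a_G}$. Multiplying it by $(a_1,a_2)$ gives $\Phi_\pi$. Since $c$ inverts the centre, $\Phi_\pi$ has values in $H_{a_1a_2a_G}$, and this group is conjugate to $H_{aa_G}$.

\medskip
In general, choose a $z$-extension $1\to Z\to G_1\to G\to1$ over $F$. Thus $Z$ is a central induced torus, and $G_{1,\rm der}$ is simply connected. The maps $G_1(F)\to G(F)$ and $G_1(F')\to G(F')$ are onto. Dually, we have $\hG\subset\hG_1=\hG\cdot Z(\hG_1)$, and an exact sequence
$$1\to Z(\hG)\to Z(\hG_1)\to\widehat Z\to1 .$$
The inflation $\pi_1$ of $\pi$ to $G_1(F')$ satisfies the hypothesis of the theorem for the same cocycle $a$. Moreover $a_{G_1}=a_G$, and $\Phi_{\pi_1}$ is the composite of $\Phi_\pi$ with the inclusion of $L$-groups.

Apply the previous step to $\pi_1$, and write the conjugating element as the product of a central element and an element of $\hG\times\hG$. We find that a $\hG\times\hG$-conjugate of $\Phi_\pi$ has values in the subgroup attached to $G_1$ and to the cocycle $aa_G\,\partial z$, for some $z\in Z(\hG_1)$. As $\Phi_\pi$ has values in $(\hG\times\hG)\rtimes W$, the coboundary $\partial z$ has values in $Z(\hG)$. So the image of $z$ in $\widehat Z$ is fixed by $W$.

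Since $Z$ is induced, $\widehat Z^W$ is a torus, and the identity component of $Z(\hG_1)^W$ maps onto it. We may therefore multiply $z$ by an element of $Z(\hG_1)^W$ and assume that $z\in Z(\hG)$; this does not change $\partial z$. Then the above conjugate of $\Phi_\pi$ has values in $H_{aa_G\partial z}$, which is conjugate to $H_{aa_G}$ under $\hG\times\hG$. This ends the proof of Theorem \ref{main}. \qed

\begin{remark}
The proof of Proposition \ref{supp} only uses that every element of the Bernstein centre which kills $C_c^\infty(\Sigma,k)$ kills $\pi^\vee$. So the conclusion of Theorem \ref{main} for $a=1$ also holds if $\pi^\vee$ is a subquotient of $C_c^\infty(G(F')/G(F),k)$. It holds as well if one of the groups
$$\Ext^i_{G(F)}(\pi,k)=\Ext^i_{G(F')}\big(C_c^\infty(G(F')/G(F),k),\pi^\vee\big)$$
is non-zero.
\end{remark}

\begin{remark}
The converse of Theorem \ref{main} cannot be stated with $\phi_\pi$ alone. Over $\Ql$, the Steinberg representation of $\GL_2(F')$ has the same semisimple parameter as the trivial representation, but has no $\GL_2(F)$-invariant form. Prasad's multiplicity formula involves the monodromy and the position of $\pi$ in its packet. It also involves a sum over the pure inner forms of $G$ which become trivial over $F'$, and a sum over the extensions of the parameter. Those two sums do appear above, as the orbits of $G(F')$ on $\Sigma$ and as the extensions $\psi$ of $\psi'$ in \S\ref{Su}. We have not computed the corresponding multiplicities.
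\end{remark}

\end{document}
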